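# From Approximate to Exact: Parameterized MinCSP over Finite Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** In MinCSP(Γ) we are given constraints over a finite language Γ and must decide whether some assignment violates at most $k$ of them. The parameterized complexity of this problem is classified for the Boolean domain. Over larger domains, an FPT-approximation has sometimes been refined to an exact algorithm by problem-specific methods, most recently for two-variable equations modulo a prime power. We determine, for every finite language over every finite domain, when such a refinement is possible. The answer involves one obstruction, which we call a *crossing*. If the core of Γ has a crossing, or has no near-unanimity polymorphism, then MinCSP(Γ) is W[1]-hard. Otherwise, any FPT-approximation, whatever its ratio, yields an exact randomized FPT algorithm. Hence every FPT-approximable finite-domain MinCSP is either randomized FPT or W[1]-hard. The algorithm uses approximate solutions to fix most variables. It then either assembles a solution from smaller ones, or confines the search to a few small sets of constraints.

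## 1 Introduction

Many optimization problems ask us to satisfy a system of constraints up to a few exceptions. Examples are Edge Bipartization, Almost 2-SAT, Directed Multicut with a fixed number of terminal pairs, and Min-2-Lin($\mathbb Z_m$), where the constraints are two-variable equations modulo $m$. Each is the problem MinCSP(Γ) for a finite set Γ of relations over a finite domain. Throughout, the parameter is the number $k$ of violated constraints.

On the Boolean domain, Bonnet, Egri, Lin and Marx [4] classified constant-factor FPT-approximability, and Kim, Kratsch, Pilipczuk and Wahlström [16] proved an FPT versus W[1]-hard dichotomy. Larger domains have been studied one family at a time. Dabrowski, Jonsson, Ordyniak, Osipov and Wahlström [8] gave an FPT 2-approximation for Min-2-Lin($\mathbb Z_{p^n}$) and asked for an exact algorithm. They later found one, using a new covering theorem for biased graphs [9]. In contrast, Min-2-Lin($\mathbb Z_6$) is approximable but W[1]-hard [6, 8]. Similarly, Directed Multicut is approximable for any fixed number of pairs, FPT for three pairs [14], and W[1]-hard for four [19].

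Refining approximations has been proposed as a route towards exact classifications [7]. We show exactly when this route succeeds. Call MinCSP(Γ) *FPT-approximable* if, for some computable function $g$, an FPT algorithm finds an assignment of cost at most $g(k)$ whenever one of cost at most $k$ exists. Every language can be replaced by its core. Crossings are defined in Section 2.

**Theorem 1.** *Let Γ be a finite core language with a near-unanimity polymorphism and no crossing. If MinCSP(Γ) is FPT-approximable, then it has a randomized FPT algorithm.*

Both algebraic conditions are necessary.

**Theorem 2.** *If a finite core language Γ has a crossing, or has no near-unanimity polymorphism, then MinCSP(Γ) is W[1]-hard.*

Neither theorem assumes that Γ contains equality or any unary relation.

**Corollary 3.** *Every FPT-approximable finite-domain MinCSP is randomized FPT or W[1]-hard. In particular, this dichotomy holds for all finite languages that*

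1. *have a median polymorphism, that is, embed in some $\{0,1\}^m$ so that the domain and relations are closed under coordinatewise majority;*
2. *are preserved by the meet and join of a lattice; or*
3. *are primitively positively definable from two-variable equations over $\mathbb Z_m$, for any $m$.*

For (1), replace each constraint by boundedly many 2-clauses and apply the algorithm for Almost 2-SAT [20]. For (2), a constant-factor approximation is given in [17]. For (3), replace each constraint by its definition and apply [8] or [9].

We do not prove that the languages in Theorem 1 are always approximable. That statement is all that separates these results from a dichotomy for every finite language.

### 1.1 FPT algorithm

As a warm-up, consider cutting a directed path. There is one solution per edge, and the values at any other edge record only whether the cut lies before or after it. Now take two paths and pair up their edges, so that each pair can be deleted at unit cost. The solutions then carry two linear orders. With arbitrary pairings this leads to the W[1]-hard problem Paired Min Cut [16, 18]. A crossing is an abstract version of this situation.

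Our algorithm works by induction on $k$ and has three ingredients.

First, we use approximate solutions to compute boundedly many partial assignments, each fixing most variables. Every optimal solution is compatible with one of them, unless it meets a small exceptional set.

Second, we describe possible solutions coarsely by *candidates*. We cannot afford to test whether a candidate contains a solution. By induction, however, we can test whether it contains every cheaper fragment that a solution would supply. If fragments from different candidates fit together, we accept.

Third, if they never fit together, then the surviving candidates behave like a family of indivisible optimal solutions. In the absence of crossings, such a family is governed by one linear order. This lets us cover the candidates by small *containers*, on which we recurse.

### 1.2 Hardness results

A crossing provides a gadget that selects a pair from an arbitrary binary relation and reveals each coordinate up to boundedly many possibilities. The list version of 2-CSP, proved W[1]-hard by Guruswami, Ren and Sandeep [13], tolerates this ambiguity. Without near-unanimity, we use a theorem of Barto [2] to express long disjunctions.

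**Related work.** The closest precedent for the algorithm is the work of Hatzel et al. [14], where large grids between pairs of linear orders are shown to be irrelevant. Near-unanimity was identified as necessary for polynomial-time constant-factor approximation by Dalmau, Krokhin and Manokaran [10], and the first half of Section 4 is a parameterized counterpart. Our treatment of exceptional sets uses Clarkson's reweighting idea [5].

## 2 Preliminaries

**Constraint languages.** Let Γ be a finite set of nonempty relations over a finite domain $D$.

> **MinCSP(Γ)**
> *Instance:* A multiset of Γ-constraints and an integer $k$.
> *Parameter:* $k$.
> *Question:* Does some assignment violate at most $k$ constraints?

Endomorphisms do not increase cost, so we assume that Γ is a *core*: every endomorphism is a bijection. We ignore the trivial case $|D|=1$. By adding dummy coordinates, we regard all relations as subsets of $A=D^r$. A randomized FPT algorithm never accepts a no-instance, and accepts a yes-instance with probability at least $1/2$.

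**Polymorphisms.** A *polymorphism* is an operation on $D$ that preserves every relation of Γ when applied coordinatewise. All polymorphisms in this paper are idempotent, that is, $f(a,\dots,a)=a$. Their arguments may be indexed by any finite set. A *subalgebra* is a set of tuples closed under polymorphisms, and $\mathrm{Sg}(S)$ is the subalgebra generated by $S$. A polymorphism is *near-unanimity* (NU) if it returns $a$ whenever all but one of its arguments equal $a$. We use three standard facts; see [3].

- **(F1)** By idempotence, $\mathrm{Sg}(S_1\times\dots\times S_n)=\mathrm{Sg}(S_1)\times\dots\times\mathrm{Sg}(S_n)$.
- **(F2)** Any fixed subalgebra of a power of $D$ can be used as a *crisp* (undeletable) constraint. It has a primitive positive definition from Γ and constants. Constants are simulated by a copy of the core, and crispness by repetition.
- **(F3)** Suppose Γ has an NU polymorphism of arity $d+1$. Then a partial tuple extends to a member of a subalgebra whenever each of its restrictions to at most $d$ coordinates does [1]. Systems of crisp constraints are solvable in polynomial time [11].

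**Arrays and patterns.** An *array of width $k$* has a finite set $X$ of *sites* and variables $X\times[k]$ taking values in $A$. Each variable has a relation from Γ, and is *violated* if its value lies outside that relation. The array also has assignments $b_y$ for $y\in X$, where $b_y$ violates exactly $\{y\}\times[k]$.

The *cost* of a polymorphism $f$ indexed by $X$ is the number of variables violated by $f((b_y)_{y\in X})$. If these variables are exactly $\{x\}\times[k]$, then $x$ is the *centre* of $f$. An array of width $k\ge1$ is *rigid* if every $f$ of cost at most $k$ has a centre.

An *$s$-dimensional pattern* $P$ of width $k$ is a list of constraints $(R_i,t_i,P_i)$, $i\in[k]$, with
$$R_i\in\Gamma,\qquad t_i\in A\setminus R_i,\qquad P_i:\{-,+\}^s\to R_i .$$
A *frame* is a finite nonempty set $X$ with linear orders $<_1,\dots,<_s$. For $y\ne x$, let $\sigma(y,x)$ have $j$-th entry $-$ if $y<_jx$, and $+$ otherwise. The pattern defines an array on $X$ by
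$$b_y(y,i)=t_i,\qquad b_y(x,i)=P_i(\sigma(y,x))\quad(x\neq y).$$
The pattern is *rigid* if its array is rigid on every frame.

For $S\subseteq X$, let $f_S(a,a')$ be the binary operation obtained from $f$ by putting $a$ in the positions of $S$ and $a'$ elsewhere. We say that $f$ *pivots* at $x$ in an order if $f_S\ne f_{S'}$ for all initial segments $S\not\ni x$ and $S'\ni x$ of that order.

**Definition 4.** A *crossing* is a rigid two-dimensional pattern, of some width $k$, such that every polymorphism of cost at most $k$ on any frame pivots at its centre in both orders.

**Example.** For two-variable equations over $\mathbb Z_6$, take one constraint $u=v$ with $t_1=(1,0)$ and $P_1(\sigma)=(c,c)$. Here $c\bmod 2$ is the indicator of $\sigma_1=+$, and $c\bmod 3$ is the indicator of $\sigma_2=+$. Polymorphisms act separately modulo 2 and modulo 3. As $S$ grows along $<_1$, the value $f_S(0,1)\bmod 2$ goes from 1 to 0, and every change violates the site just added. The same holds modulo 3 along $<_2$. Cost at most 1 therefore forces a single change in each order, at a common site. So this pattern is a crossing.

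**Ramsey theory.** Besides Ramsey's theorem we use its product version [12]. Suppose the points of $[N]^s$, and the ordered pairs of points that differ in every coordinate, are coloured with boundedly many colours. For large $N$ there is a large subgrid on which all points have one colour and the colour of a pair $(y,x)$ depends only on $\sigma(y,x)$.

## 3 FPT Algorithm

In this section Γ satisfies the hypotheses of Theorem 1, with an NU polymorphism of arity $d+1$. Section 3.1 derives the theorem from a container lemma. Section 3.2 collects the consequences of having no crossing. Section 3.3 shows how to fix variables, and Section 3.4 proves the container lemma.

### 3.1 Algorithm Summary

We treat each constraint as a variable with values in $A$. An *instance* is then a triple $I=(U,B,(R_x)_{x\in U})$. Here $R_x\in\Gamma$, and $B$ is a subalgebra of $A^U$, stored through its projections onto at most $d$ coordinates. Put
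$$\mathrm{viol}(b)=\{x: b(x)\notin R_x\},\qquad \mathrm{opt}(I)=\min_{b\in B}|\mathrm{viol}(b)| .$$
An *optimal set* is a set $\mathrm{viol}(b)$ attaining this minimum. A set $Z$ *admits* a partial assignment $\pi$ if some $b\in B$ extends $\pi$ and has $\mathrm{viol}(b)\subseteq Z$.

By (F3), we can compute this representation and test admission in polynomial time. We can also fix values, make variables crisp and project variables away. By (F2), the approximation algorithm gives an *oracle* that finds $b\in B$ with $|\mathrm{viol}(b)|\le g=g(k)$ whenever $\mathrm{opt}(I)\le k$. A randomized oracle can be amplified, so we disregard its errors.

Instances carry auxiliary weights $w:U\to\mathbb Z_{>0}$, which do not affect cost. We write $\mu=w/w(U)$. A procedure is *efficient* if it takes time $M\cdot w(U)^{O(1)}$ and makes at most $M$ queries "$\mathrm{opt}(I')\le k'$?", with $k'<k$, on instances with at most $|U|$ variables. Here $M$ is computable from $k$ and the stated precision, and the exponent depends on neither.

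**Lemma 5.** *For every $k\ge1$ and rational $\varepsilon>0$, an efficient procedure either correctly reports $\mathrm{opt}(I)\le k$, or returns a set $Y\subseteq U$ and a list of containers $V\subseteq U$ with coefficients $\xi_V\ge0$, such that:*

1. *$\mu(Y)\le\varepsilon$, every container has $\mu(V)\le\frac12$, and $\sum_V\xi_V\,\mu(V)^2\le\varepsilon$;*
2. *if $\mathrm{opt}(I)=k$, then every optimal set $Z$ meets $Y$ or satisfies $\sum_{V\supseteq Z}\xi_V\ge\frac14$.*

*False negative answers to the queries can affect only (2).*

**Proof of Theorem 1.** Let $n=|U|$. Fix an integer $a_0\ge2$ that bounds the exponents of the polynomial-time work. We show by induction that budget $k$ can be handled in time $M(k)\,n^{a_k}$, with $M$ computable and $a_k=a_{k-1}+2^{-k}$. The case $k=0$ is (F3).

Let $k\ge1$. We first test whether $\mathrm{opt}(I)<k$. Put
$$a=a_{k-1},\qquad q=2^k(a_0+6),\qquad \Lambda=2^{k(q+1)} .$$
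Choose an integer $L$ with $e^{-L/4}<1-2^{-1/q}$, and let $\varepsilon=\min\{1/\Lambda,\,1/(4L)\}$.

We explore a random tree of weighted instances with a counter $t$, starting from unit weights and $t=0$. At each node, apply Lemma 5 and accept if it reports $\mathrm{opt}\le k$. Otherwise create two kinds of children.

- If $t+1\le(\log_2 n)/q$, multiply the weights on $Y$ by $\Lambda$ and increase $t$ by one.
- For each nonempty container $V$, independently with probability $\min\{1,L\xi_V\}$, make $U\setminus V$ crisp and project onto $V$.

The optimum never decreases, so acceptance is correct.

Give a node the potential $w(U)^a\,2^{-(a+2)t}$. Reweighting at most doubles $w(U)$, so the first child has at most a quarter of its parent's potential. In expectation, the container children have at most another quarter in total. The expected sum of all potentials is thus at most $2n^a$. Each node takes time $O_k(w(U)^a)$, so the expected total time is $O_k(n^{a+(a+2)/q})$.

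Suppose that $\mathrm{opt}(I)=k$, and fix an optimal set $Z$. Follow the reweighting child when $Z$ meets $Y$, and otherwise follow a container that includes $Z$. After $t$ reweightings, some element of $Z$ has weight at least $\Lambda^{t/k}$, while $w(U)\le2^tn$. Hence $t\le(\log_2n)/q$, and the reweighting child exists whenever we need it. Each container step at least halves $w(U)$, so the path has at most $3\log_2n$ steps.

Amplify the queries so that each node accepts or continues the path with probability at least $2^{-1/q}$. The choice of $L$ makes this possible. The tree then accepts with probability at least $\frac12n^{-3/q}$. Repeat $O(n^{3/q})$ times, and stop if the time exceeds a large constant multiple of the bound on its expectation. The resulting exponent is $a+(a+5)/q\le a_k$. ∎

### 3.2 Polymorphisms Without Crossings

Let $P$ and $Q$ be patterns with the same dimension and relations. We say that $Q$ is *derived* from $P$ if every frame $X$ extends to a frame $\hat X$, partitioned into blocks $X_y\ni y$ for $y\in X$, with the following property. In the array of $P$ on $\hat X$, some polymorphism applied to $(b_u)_{u\in X_y}$ violates exactly $\{y\}\times[k]$, and agrees on $X\times[k]$ with the assignment $b_y$ of $Q$.

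Composing polymorphisms shows that derivation is transitive and preserves rigidity. It also survives deleting corresponding constraints from both patterns.

**Lemma 6.** *From every rigid pattern $P$ one can derive a pattern $Q$ whose maps $Q_i$ together depend on at most one coordinate. Moreover, $Q_i$ ignores every coordinate that $P_i$ ignores.*

*Proof.* Suppose $P$ depends on two coordinates $j\ne j'$. It suffices to eliminate one of them. Restricting to frames in which all orders other than $<_j$ coincide gives a rigid two-dimensional pattern, which is not a crossing. So there is a frame $X_0$ and a polymorphism $f$ with a centre $c$ at which $f$ fails to pivot in $<_j$ or in $<_{j'}$. After renaming, there are initial segments $S\subset S'$ of $<_j$ with $c\in S'\setminus S$ and $f_S=f_{S'}$.

Given $X$, let $\hat X=X\times X_0$, and identify $y$ with $(y,c)$. For $l\ne j$, the order $<_l$ is lexicographic. In $<_j$, first compare according to the zones $S$, $S'\setminus S$, $X_0\setminus S'$ of the second component, and then lexicographically.

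Each block $\{y\}\times X_0$ is a copy of $X_0$. Applying $f$ to it therefore violates exactly the site $(y,c)$, with values there that do not depend on $y$. Let $x\ne y$ and $\sigma=\sigma(y,x)$, and let $\sigma^\pm$ be $\sigma$ with entry $j$ set to $\pm$. The value at $((x,c),i)$ is
$$f_{S'}\big(P_i(\sigma^-),P_i(\sigma^+)\big)\ \text{ if }\sigma_j=-,\qquad f_{S}\big(P_i(\sigma^-),P_i(\sigma^+)\big)\ \text{ if }\sigma_j=+ .$$
These values are equal, and they define $Q_i(\sigma)$. ∎

In dimension one, we describe a constraint by its relation and the triple $(\lambda,t,\rho)=(P_i(-),t_i,P_i(+))$. The constraint is *flat* if $\lambda=\rho$. For a position $y$ of a polymorphism $f$ with ordered arguments, define $\ell^f_y:A^3\to A^3$ by
$$\ell^f_y(\lambda,t,\rho)=(\varphi(\lambda),\varphi(t),\varphi(\rho)),\qquad\text{where }\varphi(a)=f(\lambda,\dots,\lambda,\underset{y}{a},\rho,\dots,\rho).$$
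Let $P^y$ consist of the images under $\ell^f_y$ of the constraints that $f$ violates at $y$.

We can replace position $y$ by $n$ consecutive positions, forming
$$f[y\leftarrow f']=f'\big(f(\dots,z_1,\dots),\ \dots,\ f(\dots,z_n,\dots)\big).$$
The maps $\ell$ at the old positions are unchanged, and the map at a new position $z$ is $\ell^{f'}_z\circ\ell^f_y$. Thus the violations of $f$ at $y$ are replaced by the violations of $f'$ on $P^y$.

**Lemma 7.** *Every one-dimensional pattern $P$ of width $k\ge0$ has an NU polymorphism of cost at most $k$.*

*Proof.* We first show that no rigid one-dimensional pattern has a flat constraint. Otherwise, form a two-dimensional pattern from two copies of it, one following each order. A polymorphism within the combined budget has a centre in each copy. The flat constraint takes identical values in the two copies, so these centres coincide. Hence the new pattern is rigid.

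Apply Lemma 6. In the derived pattern, one of the two copies has only constant maps. That copy is derived from a rigid pattern, so it is rigid. But an NU polymorphism has cost zero on it, a contradiction.

Now let Σ be the pattern of all flat constraints. Choose $f$ to minimize its cost on $P$, then to minimize its cost on Σ, and then to maximize the number of sites with a violation. The identity shows that the first cost is at most $k$.

Suppose $f$ violates a constraint of Σ at $y$. Let $Q$ consist of $\Sigma^y$ and $|\Sigma|+1$ copies of $P^y$. Let $f'$ have cost at most $|Q|$ on $Q$, and compare $f[y\leftarrow f']$ with $f$. The two minimality conditions force $f'$ to have cost exactly $|P^y|$ on $P^y$ and exactly $|\Sigma^y|$ on $\Sigma^y$. The maximality condition puts all these violations at one site. So $Q$ is rigid and has a flat constraint, which is impossible.

Hence $f$ has cost zero on Σ. Suppose $f(a,\dots,a,a',a,\dots,a)=a''\ne a$ for some $a,a'\in D$. As Γ is a core, replacing $a$ by $a''$ takes some tuple $\lambda$ of some relation $R$ outside $R$. Let $t$ be $\lambda$ with $a$ replaced by $a'$. Then $f(\lambda,\dots,t,\dots,\lambda)\notin R$, so $t\notin R$ and $f$ violates the flat constraint $(\lambda,t,\lambda)$. This contradiction shows that $f$ is NU. ∎

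**Lemma 8.** *Every one-dimensional pattern $P$ of width $k$ has a polymorphism $f_P$ of cost at most $k$ with the following property. For each position $y$ there is a ternary polymorphism $J_y$ such that $J_y(a,a',a)=a$ for all $a,a'$, and $J_y(\lambda,t,\rho)=t$ for every $(\lambda,t,\rho)$ in the image of $\ell^{f_P}_y$.*

*Proof.* Let Ψ be the set of maps $\ell^{f'}_z$ with $f'$ an NU polymorphism. Substituting one NU polymorphism into another as above gives an NU polymorphism, so Ψ is closed under composition. Call a position $y$ of $f$ *stable* if $\ell^f_y=\ell^{f'}_z\circ\ell^f_y$ for some NU polymorphism $f'$ and position $z$. In that case we may take $J_y(a,a',a'')=f'(a,\dots,a,a',a'',\dots,a'')$, with $a'$ in position $z$.

Start with the identity. While some position $y$ is unstable, substitute there the NU polymorphism that Lemma 7 gives for $P^y$. The cost never increases. If the same map $\ell$ occurred at a position and at one of its descendants, the former would have been stable. There are finitely many maps $A^3\to A^3$, so the depth is bounded and the process ends. ∎

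There are finitely many one-dimensional patterns of width $k$. We find all the $f_P$ by exhaustive search, and let $n_0$ bound their arities.

### 3.3 Fixing Variables

This subsection proves the following lemma. It is the only place where the oracle is used.

**Lemma 9.** *For every $k\ge1$ there is a computable rational $\delta>0$ such that, for every rational $\theta>0$, an efficient procedure does the following. Given a weighted instance and $U'\subseteq U$, it either correctly reports $\mathrm{opt}(I)\le k$, or returns a set $Y$ with $\mu(Y)\le\theta$ and at most $M(k,\theta)$ partial assignments. Each of them violates nothing and has as its domain a subset of $U'$ of measure at least $\delta\mu(U')$. If $\mathrm{opt}(I)=k$, then every optimal set disjoint from $Y$ admits one of them.*

#### 3.3.1 Candidates and Ladders

Suppose $U$ is divided into *parts* on which $R_x$ is constant. A *candidate* $e$ consists of:

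- a partial assignment $\pi_e$ that violates nothing;
- parts $U_1,\dots,U_k$, not necessarily distinct, that are disjoint from the domain of $\pi_e$;
- values $t_i\notin R_i$, where $R_i$ is the relation of $U_i$.

Put $U_e=\bigcup_iU_i$ and $B_e=\{b\in B: b\supseteq\pi_e,\ \mathrm{viol}(b)\subseteq U_e\}$. We say that $e$ *describes* $\beta\in B_e$ if $\beta$ violates exactly $k$ variables $z_1,\dots,z_k$, with $z_i\in U_i$ and $\beta(z_i)=t_i$.

A *filter* for $e$ is a list $\varphi$ of maps $\varphi_i:A\to A$ with $\varphi_i(R_i)\subseteq R_i$, such that equal parts have equal maps. Applying $\varphi_i$ on $U_i$ turns each $b\in B_e$ into a tuple $\varphi(b)\in A^{U_e}$. Let $I_{e,\varphi}$ be the instance on $U_e$ with subalgebra $\mathrm{Sg}(\varphi(B_e))$. Its projections are computable from those of $B_e$. Let $c(\varphi)=|\{i:\varphi_i(t_i)\notin R_i\}|$. The candidate is *plausible* if
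$$\mathrm{opt}(I_{e,\varphi})\le c(\varphi)\quad\text{for every filter }\varphi\text{ with }c(\varphi)<k .$$
This can be tested with boundedly many queries. A candidate that describes an assignment is plausible. If a false negative makes us reject a plausible candidate, we simply treat it as implausible.

Put $m=2n_0(2d+2)$ and $\delta=(2|A|)^{-m}$. A *ladder* is a sequence $\gamma_1,e_1,\dots,\gamma_m,e_m$ of assignments $\gamma_l\in B$ and plausible candidates with the following properties.

- **(L1)** For each $l$ and $x\in\mathrm{viol}(\gamma_l)$, all members of the sequence before $\gamma_l$ give $x$ a common value in $R_x$, and so do all members after $\gamma_l$. A candidate $e$ gives the value $\pi_e(x)$.
- **(L2)** All candidates have the same $R_i$ and $t_i$. There are $\lambda_i,\rho_i\in R_i$ such that, on the $i$-th part of $e_j$, the assignment $\gamma_l$ is constantly $\lambda_i$ if $l\le j$, and constantly $\rho_i$ if $l>j$.
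- **(L3)** The set $F\subseteq U'$ on which all $\gamma_l$ agree has $\mu(F)\ge\delta\mu(U')$.

Condition (L2) defines a one-dimensional pattern $P$. We call $e_{m/2}$ the *middle* of the ladder. By (L1), the sets $\mathrm{viol}(\gamma_l)$ are disjoint, so $\gamma_1|_F$ violates nothing.

**Lemma 10.** *Consider a ladder with pattern $P$. If $f_P$ has no centre, then $\mathrm{opt}(I)\le k$. If $f_P$ has a centre and the middle describes $\beta$, then $\mathrm{viol}(\beta)$ admits $\gamma_1|_F$.*

*Proof.* Call $e_l$ a *station* if $l<m$ and $2d+2$ divides $l$. Its *left guards* are the $d+1$ assignments $\gamma$ immediately before it, and its *right guards* are the $d+1$ immediately after it. Let $f=f_P$ have arity $n\le n_0$. Choose consecutive stations $e^1,\dots,e^n$. If $f$ has centre $j$, choose them so that $e^j$ is the middle. Give $e^j$ the filter
$$\varphi^j_i(a)=f(\lambda_i,\dots,\lambda_i,\underset{j}{a},\rho_i,\dots,\rho_i).$$
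Then $\sum_jc(\varphi^j)\le k$. Let $C=\bigcup_l\mathrm{viol}(\gamma_l)$, and let $B'$ be generated by all the $\gamma_l$ and all the sets $B_{e^j}$.

We claim that for any $b_j\in B_{e^j}$, $j\in[n]$, some $b\in B'$ satisfies
$$b=\varphi^j(b_j)\text{ on each }U_{e^j},\qquad b=f(\pi_{e^1},\dots,\pi_{e^n})\text{ on }C,\qquad b=\gamma_1\text{ on }F.\tag{1}$$
By (F3), it suffices to meet these requirements on an arbitrary set of at most $d$ variables. For each $j$, choose a left guard $u_j$ and a right guard $v_j$ of $e^j$ that violate none of these variables. Put $G_0=f$ and
$$G_j(\mathbf z)=J_j\big(G_{j-1}(\mathbf z[j\leftarrow u_j]),\ G_{j-1}(\mathbf z),\ G_{j-1}(\mathbf z[j\leftarrow v_j])\big),$$
where $\mathbf z[j\leftarrow u]$ replaces the $j$-th entry by $u$. Let $b=G_n(b_1,\dots,b_n)\in B'$.

At a variable $x$ with $u_j(x)=v_j(x)$, step $j$ just overwrites argument $j$ with that value. This gives two evaluation rules.

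- If $u_j(x)=v_j(x)$ for all $j$, then $b(x)=f(u_1(x),\dots,u_n(x))$.
- If the guards $u_1,v_1,\dots,u_j$ give $x$ a value $\lambda$, and the remaining chosen guards give it $\rho$, then $b(x)=J_j(\ell^f_j(\lambda,b_j(x),\rho))$. By Lemma 8, this equals $f(\lambda,\dots,\lambda,b_j(x),\rho,\dots,\rho)$.

The first rule handles $x\in F$. The second handles $x\in U_{e^j}$, by (L2). If a chosen variable $x$ lies in $\mathrm{viol}(\gamma_l)$, then $\gamma_l$ is not a chosen guard. By (L1), the second rule applies when $\gamma_l$ lies between some $u_j$ and $v_j$, and the first applies otherwise. Both give the value required in (1). This proves the claim.

By (F1), the claim remains true with each $\varphi^j(b_j)$ replaced by any $a_j\in\mathrm{Sg}(\varphi^j(B_{e^j}))$. The resulting $b$ satisfies $C$. It also satisfies every variable outside $C\cup\bigcup_jU_{e^j}$, because all generators of $B'$ do. Hence $\mathrm{viol}(b)\subseteq\bigcup_j\mathrm{viol}(a_j)$.

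If $f$ has no centre, then every $c(\varphi^j)<k$, and plausibility supplies tuples $a_j$ of total cost at most $k$. If $f$ has centre $j$, take $a_j=\varphi^j(\beta)$. At the other stations, plausibility supplies tuples of cost zero. ∎

#### 3.3.2 Covers

We will build ladders from assignments whose violations lie in a bounded *pool* $W\subseteq U$. Composing the NU polymorphism with itself in a tree of depth greater than $\log_2d$ gives a polymorphism $f^*$ that returns $a$ whenever at most $d$ arguments differ from $a$. Let $\kappa$ be its arity.

**Lemma 11.** *Let $\tau$ be a partial assignment, let $c_j,c'_j\in B$ for $j\in[\kappa]$, and let $S_1,\dots,S_\kappa$ be disjoint sets with union $S$. Suppose that each $c_j$ extends $\tau$, that $c_j$ and $c'_j$ agree on $S\setminus S_j$, and that no $c'_j$ violates a variable of $S$. Then $\tau$ is admitted by $\bigcup_j(\mathrm{viol}(c_j)\cup\mathrm{viol}(c'_j))\setminus S$.*

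*Proof.* It suffices to find a member of the subalgebra generated by these assignments that extends $\tau$ and equals $f^*(c'_1,\dots,c'_\kappa)$ on $S$. Consider any set of at most $d$ variables. Apply $f^*$ with $c'_j$ in position $j$ if $S_j$ meets this set, and with $c_j$ otherwise. At most $d$ arguments fail to extend $\tau$, and the result has all the required values on the set. Now apply (F3). ∎

We will fix an integer $N$ and a rational $\eta>0$ below. A set $C\subseteq W$ *covers* $b\in B$ if $|C|\le\kappa g$ and
$$\Pr_{(x_1,\dots,x_d)\sim\mu^d}\big[\,C\text{ admits }b|_{\{x_1,\dots,x_d\}}\,\big]\ge1-\eta .$$
Call $b$ *well covered* in $W$ if it has $\kappa gN$ pairwise disjoint covers.

A sequence of assignments $b_j$ is *homogeneous* on sets $T_j$ if, for each $j$, all earlier assignments agree on $T_j$, and all later assignments agree on $T_j$. If the $T_j$ have bounded size, Ramsey's theorem gives long homogeneous subsequences.

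**Lemma 12.** *Let $b_1,b_2,\dots\in B$ have disjoint violation sets of size at most $g$. If the sequence is longer than a computable function of $g$, $N$ and $\eta$, then some $b_j$ is well covered in $\bigcup_{l<j}\mathrm{viol}(b_l)$.*

*Proof.* Put $q=\kappa^2gN+1$ and $H=\lceil q|A|^d/\eta\rceil$. Take a subsequence of length $q^H$ that is homogeneous on its violation sets. Split it into $q$ equal intervals, and continue recursively.

For $\mathbf x\sim\mu^d$, consider the set of tuples $b(\mathbf x)$ as $b$ ranges over an interval. Its expected size, averaged over the intervals at a given depth, lies in $[1,|A|^d]$ and does not increase with depth. So for some interval, the average expected decrease on passing to a child is at most $|A|^d/H$. With probability at least $1-\eta$, all $q$ children of this interval have the same set of tuples.

Take $b$ in the last child, and divide the other children into $\kappa gN$ groups of $\kappa$. In one group, let $c'_1,\dots,c'_\kappa$ be the first members of its children. In the event above, the $j$-th child contains some $c_j$ with $c_j(\mathbf x)=b(\mathbf x)$. Apply Lemma 11 with $S_j=\mathrm{viol}(c_j)\setminus\mathrm{viol}(c'_j)$. It shows that $\bigcup_j\mathrm{viol}(c'_j)$ admits $b|_{\mathbf x}$. Each group therefore gives a cover of $b$, and these covers are disjoint. ∎

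#### 3.3.3 Finding Ladders

**Proof of Lemma 9.** Choose $N>d$ large enough for the Ramsey arguments below, which depend only on Γ, $k$ and $g$. Then choose $\eta<(\theta/g)^d/(\kappa gN^{d+2})$. Start with $W=\emptyset$ and proceed as follows.

1. For each $x\in W$, query whether projecting $x$ away leaves an instance of optimum at most $k-1$. If so, report $\mathrm{opt}(I)\le k$.
2. For each assignment to $W$ that $W$ admits, choose a *representative* extension in $B$ that violates nothing outside $W$. Partition $U$ according to membership in $W$, the relation $R_x$, and the values of all representatives.
3. List the plausible candidates whose partial assignment has domain $W$, and all ladders formed from them and the representatives. Call $\pi$ *bad* if $\pi=\pi_e$ for a listed candidate $e$ that is not the middle of a listed ladder.
4. Build a list $\mathcal L$ of assignments, initially empty and with repetitions allowed. Let $Y$ be the set of variables $x$ violated by $w(x)$ members of $\mathcal L$. For each bad $\pi$, ask the oracle for some $b\supseteq\pi$ of cost at most $g$ that satisfies $Y$. When it returns one:
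   - if $b$ has cost at most $k$, report $\mathrm{opt}(I)\le k$;
   - otherwise, if $b$ is not well covered in $W$, add $\mathrm{viol}(b)$ to $W$ and return to step 1;
   - otherwise, append $b$ to $\mathcal L$, update $Y$, and ask again.
5. Once the oracle fails for every bad $\pi$, examine the listed ladders. If some $f_P$ has no centre, report $\mathrm{opt}(I)\le k$. Otherwise return $Y$ and the assignment $\gamma_1|_F$ of every ladder.

Every $b$ found in step 4 satisfies $W$. Lemma 12 therefore bounds the number of restarts, and hence $|W|$ and the number of ladders. Also $|\mathcal L|\le w(U)$. So the procedure is efficient.

Suppose that it returns $Y$, that $\mathrm{opt}(I)=k$, and that $Z=\mathrm{viol}(\beta)$ is optimal and disjoint from $Y$. By step 1, $Z$ is disjoint from $W$. The assignment $\beta|_W$ is not bad, since otherwise the oracle would have succeeded. So a candidate describing $\beta$ is the middle of a ladder, and Lemma 10 applies.

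It remains to prove that $\mu(Y)\le\theta$. Suppose not. We construct a ladder whose middle was declared not to be a middle.

*Sampling.* We have $|\mathcal L|\ge\theta w(U)/g$. A uniformly random member of $\mathcal L$ therefore violates $x$ with probability at most $g\mu(x)/\theta$. Sample $b_1,\dots,b_N$ independently. By a union bound and the choice of $\eta$, the following holds with positive probability. For every $j$, each of the $\kappa gN$ disjoint covers of $b_j$ admits the values of $b_j$ on any $d$ variables taken from the violation sets of $d$ distinct other samples.

Fix such a sample, and greedily choose pairwise disjoint covers $C_j$ of the $b_j$ among these. By (F3):

> (∗) $C_j$ admits the restriction of $b_j$ to any set formed by choosing at most one variable from each $\mathrm{viol}(b_l)$, $l\ne j$.

The sets $\mathrm{viol}(b_j)$ avoid $W$, so (∗) also shows that they are disjoint. Pass to a long subsequence that is homogeneous on $T_j=C_j\cup\mathrm{viol}(b_j)$. Enumerate $\mathrm{viol}(b_j)$ as $x_{j,1},\dots,x_{j,g}$, with repetitions if necessary.

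*Moving violations into the pool.* Let $0\le p\le g$, and let $G$ be an interval of $\kappa^p$ indices. We claim that some $c\in B$ agrees with the assignments $b_j$, $j\in G$, on every $T_l$ with $l\notin G$, and has
$$\mathrm{viol}(c)\subseteq\bigcup_{j\in G}\big(C_j\cup\{x_{j,p'}:p'>p\}\big).$$
For $p=0$, take the single assignment indexed by $G$. For $p>0$, split $G$ into equal intervals $G_1,\dots,G_\kappa$, and take $c_1,\dots,c_\kappa$ from the induction hypothesis. Let $S_l=\{x_{j,p}:j\in G_l\}$. Choose $j\in G_l$. By (∗), some $c'_l$ with violations in $C_j$ agrees with $b_j$, and hence with $c_l$, on all $S_{l'}$ with $l'\ne l$. Lemma 11, with $\tau$ the required common values, proves the claim.

*Building the ladder.* Divide the subsequence into intervals of length $\kappa^g$. For each interval, the claim gives an assignment that violates only covers from that interval. Replace it by its representative $\gamma$. Also choose a member $b$ of the interval, and a plausible candidate $e$ with $\pi_e=b|_W$ that is not a middle.

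By Ramsey's theorem, there is a long subsequence of these pairs $(\gamma,e)$ in which the candidates have the same $R_i$ and $t_i$, and the value of one pair's $\gamma$ on another pair's $i$-th part depends only on $i$ and on which pair comes first. Keep $\gamma$ from the odd pairs and $e$ from the even pairs. This alternating sequence satisfies (L2), and homogeneity gives (L1).

We may assume that at least $2m|A|$ assignments $\gamma$ remain. Then $m$ of them, chosen at random, agree at any given variable with probability at least $(2|A|)^{-m}=\delta$. So some $m$ of them satisfy (L3). Together with the candidates that follow them, they form a ladder. This is the desired contradiction. ∎

### 3.4 Computing Containers

We now prove Lemma 5. We first describe the procedure, and then bound its number of rounds by a compactness argument.

#### 3.4.1 The Procedure

Start with $\Pi_0=\{\emptyset\}$ and $M_0=1$. Suppose we have a list $\Pi_j$ of at most $M_j$ partial assignments. For each $\pi\in\Pi_j$, restrict $B$ to the extensions of $\pi$. Apply Lemma 9 with $U'=U\setminus\mathrm{dom}\,\pi$ and $\theta_j=\varepsilon/(2^{j+2}M_j)$. If it reports $\mathrm{opt}\le k$, do the same. Otherwise, extend $\pi$ by each returned assignment.

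This produces a list $\Pi_{j+1}$ of size at most $M_{j+1}=M_j\cdot M(k,\theta_j)$. Each member of $\Pi_j$ is undefined on measure at most $(1-\delta)^j$. The union $Y_0$ of all sets returned so far has measure at most $\varepsilon/2$. If $\mathrm{opt}(I)=k$, then every optimal set disjoint from $Y_0$ admits a member of $\Pi_j$.

In round $j$, the *type* of a variable $x$ records $R_x$ and the values $\pi(x)$ for all $\pi$ in $\Pi_1,\dots,\Pi_j$, with $\bot$ for undefined values. Partition $U$ by type. Let $E_j$ be the set of plausible candidates $e$ with $\pi_e\in\Pi_j$. We perform two tests.

**Assembly test.** Call $X\subseteq E_j$ *separated* if $\pi_e$ is defined on $U_{e'}$ for all distinct $e,e'\in X$. Such a family defines an array. In it, $b_e$ takes the values $t_i$ of $e$ at its own site, and the values of $\pi_e$ on the parts of the other sites. If some separated family has a non-rigid array, report $\mathrm{opt}(I)\le k$.

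To justify this, let $f$ have cost at most $k$ and no centre. On each part of $e$, fixing all other arguments of $f$ to the values of the $\pi_{e'}$ gives a unary map. These maps form a filter $\varphi^e$. We have $c(\varphi^e)<k$ and $\sum_ec(\varphi^e)\le k$. Applying $f$ to members of the sets $B_e$ shows that the projection of $\mathrm{Sg}(\bigcup_eB_e)$ onto the disjoint sets $U_e$ contains $\prod_e\varphi^e(B_e)$. By (F1) and plausibility, it contains a tuple of cost at most $k$. All other variables are satisfied by every generator.

**Covering test.** Solve the following linear program. It has a nonnegative variable $\xi_V$ for each union $V$ of parts, and a nonnegative variable $y_T$ for each part $T$.
$$\text{minimize}\quad\sum_V\xi_V\mu(V)^2+\sum_Ty_T\mu(T)$$
$$\text{subject to}\quad\sum_{V\supseteq U_e}\xi_V+\sum_{i=1}^ky_{U_i(e)}\ge1\quad\text{for all }e\in E_j .$$
Stop if the optimum is at most $\varepsilon'=\min\{\frac1{16},\frac{\varepsilon}{4k}\}$. Return the sets $V$ with $\mu(V)\le\frac12$ and their coefficients. Let $Y$ be the union of $Y_0$ and all parts with $y_T\ge\frac1{2k}$.

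Property (1) of Lemma 5 is immediate. For (2), an optimal set disjoint from $Y$ is the violation set of an assignment described by some $e\in E_j$. The parts of $e$ contribute less than $\frac12$ to its constraint. The discarded sets $V$ contribute at most $4\varepsilon'\le\frac14$. So the returned sets contribute at least $\frac14$.

Lemma 5 now follows from the next statement.

**Lemma 13.** *The procedure stops within a number of rounds that is computable from $k$ and $\varepsilon$.*

#### 3.4.2 Passing to a Limit

If both tests fail in round $j$, then LP duality gives a measure $\nu$ on $E_j$, of total mass between $\varepsilon'$ and 1, such that for every set $V$ of types
$$\nu\{e:p_i(e)\in V\}\le\mu(V)\quad(i\in[k]),\qquad \nu\{e:p_1(e),\dots,p_k(e)\in V\}\le\mu(V)^2 .\tag{2}$$
Here $p_i(e)$ is the type of the $i$-th part of $e$.

The proof uses only the finite table of types and candidates, the rigidity of its separated families, the bounds $(1-\delta)^l$ on undefined measure, and (2). For each $j$, the existence of such a table with such measures is decidable in the theory of the reals. It is therefore enough to show that they cannot exist for arbitrarily large $j$. Suppose that they do.

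Number the members of each $\Pi_l$, and fill unused entries of types with $\bot$. Record a candidate by the numbers of the successive ancestors of $\pi_e$, padded arbitrarily, together with its $k$ types and its values $t_i$. Types and candidates become points of the compact spaces
$$\mathcal T=\Gamma\times\prod_{l\ge1}(A\cup\{\bot\})^{M_l}\qquad\text{and}\qquad\prod_{l\ge1}[M_l]\times\mathcal T^k\times A^k .$$
Along a subsequence, the measures converge weakly. From now on $\mu$ and $\nu\ne0$ denote the limits, and Ω is the support of $\nu$. The inequalities (2) pass to clopen sets, and then by approximation to all Borel sets.

For $e\in\Omega$ and $x\in\mathcal T$, let $b_e(x)$ be the first entry other than $\bot$ that $x$ has along the ancestors of $e$. This partial function of $(e,x)$ has an open domain and is locally constant there. The bounds $(1-\delta)^l$ show that each $b_e$ is defined $\mu$-almost everywhere.

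Call $x\in\mathcal T$ *generic* if $b_e(x)$ is defined for almost every $e$. Call $e\in\Omega$ generic if all the $p_i(e)$ are. By Fubini's theorem and (2), almost all $x$ and $e$ are generic.

Define separated finite subsets of Ω and their arrays as before. Such an array depends on finitely many coordinates, so it occurs in one of the finite tables. Hence **every separated family in Ω is rigid**.

A *witness* for $e\in\Omega$ is a separated family $X\ni e$ together with a polymorphism $f$ that has centre $e$ on its array. The witness defines a partial function $r(x)=f((b_y(x))_{y\in X})$ on $\mathcal T$. Being a witness, and taking a given value at $x$, are preserved by small movements of $x$ and of the points of $X$ within Ω.

**Observation 14.** *Let $e_1,\dots,e_n$ be generic and separated, with witnesses $r_1,\dots,r_n$. We can perturb the witnesses, retaining finitely many prescribed values, so that they form a rigid array on the sites $e_1,\dots,e_n$. If $f$ has centre $e_j$ on this array, then $f(r_1,\dots,r_n)$ is a witness for $e_j$. The same conclusions hold for every subfamily.*

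*Proof.* In the family of $r_l$, replace each point other than $e_l$ by an independent $\nu$-random point from a small neighbourhood. Almost surely the families become disjoint, with a separated union. On the rigid array of this union, $r_l$ violates exactly the site $e_l$. The assertions follow by composing polymorphisms. ∎

#### 3.4.3 Finding Partial Orders

Let $\tau$ be a partial function from $\mathcal T$ to $A$ with finite domain. Write $e\prec^\tau_{i,a}e'$ if $e$ has a witness that extends $\tau$ and takes the value $a$ at $p_i(e')$. This relation is open, and it depends on $e'$ only through $p_i(e')$.

**Lemma 15.** *There are a nonempty open set $C\subseteq\Omega$, a finite partial function $\tau$, and restrictions $\tau_{i,a}\subseteq\tau$ for $i\in[k]$ and $a\in A$, with the following properties. Every $e\in C$ has a witness extending $\tau$. For each relation ${\prec}={\prec^{\tau_{i,a}}_{i,a}}$ and almost all $e,e',e''\in C$:*

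- **(A)** *$e\prec e'$ and $e'\prec e$ do not both hold;*
- **(B)** *$e\prec e'\prec e''$ implies $e\prec e''$.*

*Proof.* Start with $C=\Omega$ and $\tau=\emptyset$. We treat the pairs $(i,a)$ in turn, shrinking $C$ and extending $\tau$. When a pair is finished, let $\tau_{i,a}$ be the current $\tau$. Later shrinking preserves (A) and (B).

Fix $(i,a)$, and let $\prec$ refer to the current $\tau$. Suppose that (A) or (B) fails on a set of positive measure. Choose a generic, separated counterexample. Put $x=p_i(e)$ in case (A), and $x=p_i(e'')$ in case (B). In both cases $e'$ has a witness that extends $\tau$ and has value $a$ at $x$.

Let $r$ be a witness showing $e\prec e'$. In case (B), perturb $r$ so that it is also defined at the generic point $x$. Record $(e,x,r)$, and add $x\mapsto a$ to $\tau$. Shrink $C$ to a neighbourhood of $e'$ in which every point $y$ has a witness extending the new $\tau$, is separated from $e$, and satisfies $r(p_i(y))=a$.

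Suppose this continues forever, producing records $(e_l,x_l,r_l)$. Then
$$r_l(x_j)=a\qquad\text{for all }l\ne j .$$
Indeed, for $j<l$ this is part of $\tau$, and for $j>l$ it follows from the choice of neighbourhoods.

Take many records of the same case, and apply Observation 14 and Ramsey's theorem. We obtain an arbitrarily long subsequence whose array comes from a one-dimensional pattern of width $k$. There are finitely many such patterns. So by Lemma 7, some NU polymorphism $f$ has cost at most $k$ on a subsequence of these records. By rigidity, $f$ has a centre $e_j$.

In case (A), all other witnesses give the variable $(e_j,i)$ the satisfying value $a$. So does $f$, which contradicts that $e_j$ is the centre.

In case (B), applying $f$ gives a witness for $e_j$. By near-unanimity, it extends the $\tau$ that was current at step $j$, and it has value $a$ at $x_j$. This contradicts the choice of the counterexample at step $j$. ∎

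Write $\prec_{i,a}$ for the relations of Lemma 15. For $e\in C$, define
$$h_{i,a}(e)=\nu\{y\in C:y\prec_{i,a}e\}.$$
This is a Borel function of $p_i(e)$. For almost all pairs in $C$,
$$e\prec_{i,a}e'\quad\Longrightarrow\quad h_{i,a}(e)<h_{i,a}(e').\tag{3}$$

To see this, let $K_e$ be the set measured by $h_{i,a}(e)$, taken modulo null sets. By (B), almost every related pair has $K_e\subseteq K_{e'}$. Almost every pair with $K_e=K_{e'}$ lies in one of the countably many sets $G$ of positive measure on which $K_e$ has a constant value $K$. Almost all pairs in $G\cap K$ are related in both directions, so $G\cap K$ is null by (A). Hence almost no pair in $G$ is related, which proves (3).

#### 3.4.4 Building a Grid

**Proof of Lemma 13.** Keep the functions $h_{i,a}$ fixed. Shrink $C$ to a Borel set of positive measure on which each of them, say $h$, satisfies the following.

- Either $h$ is constant, or its distribution has no atoms.
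- For each $t\in[k]$, either $h$ is a function of $p_t$, or almost all its conditional distributions given $p_t$ have no atoms.

To achieve this, whenever atoms occur, restrict to one of them. In the second condition, choose the atom measurably in each fibre that has one. Both alternatives survive further restriction.

We claim that no non-constant $h$ is a function of every $p_t$. Suppose $h=h_t\circ p_t$ on $C$ for all $t$. Partition $\mathbb R$ into $s$ intervals, each with a preimage in $C$ of measure $\nu(C)/s$. For an interval $J$, put $V_J=\bigcup_th_t^{-1}(J)$. The measures $\mu(V_J)$ sum to at most $k$, so one of them is at most $k/s$. Now (2) gives $\nu(C)/s\le k^2/s^2$, which is false for large $s$.

For a non-constant $h$, let $t(h)$ be the largest $t$ such that $h$ is not a function of $p_t$. Since $h_{i,a}$ is a function of $p_i$,
$$t(h_{i,a})\ne i.\tag{4}$$

Fix an integer $N$. For each non-constant $h$, we will find disjoint intervals $J^h_1,\dots,J^h_N$ such that every set
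$$C_\alpha=\{e\in C:\ h(e)\in J^h_{\alpha_{t(h)}}\text{ for all non-constant }h\},\qquad\alpha\in[N]^k,$$
has positive measure. Let $Q^t_b$ be the event that $h\in J^h_b$ for all $h$ with $t(h)=t$.

We choose the intervals for $t=k,\dots,1$, while maintaining a set $G_t\subseteq C$ of positive measure with the following property. For every event $H$ determined by the functions with $t(h)\le t$, and all $\alpha_{t+1},\dots,\alpha_k\in[N]$,
$$\nu(G_t\cap H)>0\quad\Longrightarrow\quad\nu\Big(C\cap H\cap\bigcap_{s>t}Q^s_{\alpha_s}\Big)>0 .$$

Start with $G_k=C$. Given $G_t$, take $N$ independent points from a typical fibre of $p_t$ in $G_t$. Each $h$ with $t(h)=t$ takes distinct values at these points. Surround those values by disjoint rational intervals. There are countably many choices of intervals. So for some choice, a set of fibres of positive measure gives positive conditional measure to all of $Q^t_1,\dots,Q^t_N$. Let $G_{t-1}$ be the part of $G_t$ in these fibres.

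Every function with $t(h)<t$ is a function of $p_t$, so an event $H$ determined by such functions is a union of fibres. Thus $\nu(G_{t-1}\cap H)>0$ implies $\nu(G_t\cap H\cap Q^t_b)>0$ for each $b$. Applying the property of $G_t$ to $H\cap Q^t_b$ gives the property of $G_{t-1}$. At $t=0$ we obtain $\nu(C_\alpha)>0$ for all $\alpha$.

Choose points $e_\alpha\in C_\alpha$ independently at random. Almost surely they are generic and separated, and all their pairs satisfy (3). Give each a witness extending $\tau$, and apply Observation 14. By Ramsey's theorem and its product version, there is a subgrid, of side length tending to infinity with $N$, on which:

- the intervals $J^h_b$ are monotone in $b$, for each $h$;
- the witnesses follow a $k$-dimensional pattern $P$, on any set of sites that pairwise differ in every coordinate.

There are finitely many such patterns, so one pattern $P$ occurs for arbitrarily large subgrids. Every frame embeds in one of them, and therefore $P$ is rigid.

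By Lemma 6, some pattern $Q$ derived from $P$ ignores all coordinates except possibly one, say $j$. Consider the *$j$-th constraint* of $Q$. Let $a$ be the value of $Q_j$ when $\sigma_j=-$, and put $h=h_{j,a}$.

Take a frame $X$ in which every sign vector occurs, and embed the corresponding $\hat X$ in a subgrid. For $y\in X$, combining the witnesses in the block $X_y$ gives a witness for $e_y$. It extends $\tau$ by idempotence, and it has value $a$ at $p_j(e_x)$ for every $x\in X$ with $y<_jx$. So by (3),
$$y<_jx\quad\Longrightarrow\quad h(e_y)<h(e_x).$$
In particular, $h$ is not constant. But the comparison of $h(e_y)$ with $h(e_x)$ is decided by the order $<_{t(h)}$, and $t(h)\ne j$ by (4). The frame $X$ has pairs $y<_jx$ with either orientation in $<_{t(h)}$. This is a contradiction. ∎

This completes the proofs of Lemma 5 and Theorem 1.

## 4 Hardness Results

We prove Theorem 2 in two parts, using crisp constraints as allowed by (F2).

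**Lemma 16.** *If Γ has no NU polymorphism, then MinCSP(Γ) is W[1]-hard.*

*Proof.* We first charge a variable $z$ for differing from a given value $a\in D$. For every $R\in\Gamma$ and every tuple of $R$, add a deletable $R$-constraint on that tuple, with $z$ in place of $a$ and crisp constants elsewhere. Since Γ is a core, the total cost is zero exactly when $z=a$.

Let $\mathbf F\subseteq D^{D^2}$ be the subalgebra of binary polymorphisms, with projections $\mathsf x$ and $\mathsf y$. Applying the gadget coordinatewise gives a cost function $c$ on $\mathbf F$ that vanishes only at $\mathsf x$. Consider the subalgebra
$$S=\{(J(\mathsf x,\mathsf x,\mathsf y),\,J(\mathsf x,\mathsf y,\mathsf y),\,J(\mathsf x,\mathsf y,\mathsf x)) : J\text{ a ternary polymorphism}\}\subseteq\mathbf F^3 .$$
Operations that ignore their middle argument show that $(u,u,\mathsf x)\in S$ for all $u\in\mathbf F$. Let $E$ be the transitive closure of $\{(u,v):(u,v,\mathsf x)\in S\}$.

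If $(\mathsf x,\mathsf y)\in E$, then the corresponding operations are directed Jónsson terms, which imply congruence distributivity [15]. Barto's theorem [2] states that a finite, finitely related algebra in a congruence distributive variety has an NU term. So $(\mathsf x,\mathsf y)\notin E$. As $(\mathsf x,\mathsf y,\mathsf y)\in S$, we can choose $(u,v,z)\in S$ with $(u,v)\notin E$ and $c(z)$ minimum. Then $z\ne\mathsf x$, so $c(z)>0$.

We reduce from Multicoloured Clique, with colour classes $V_1,\dots,V_q$. The elements of our set system are the vertices and edges. Its sets are:

- each class $V_i$;
- for $i<j$, the set of edges between $V_i$ and $V_j$;
- for $x\in V_i$ and $j\ne i$, the set $V_i\setminus\{x\}$ together with the edges from $x$ to $V_j$.

Put $K=q+\binom q2$. The $K$ vertices and edges of a multicoloured clique meet every set exactly once. Conversely, any hitting set of size at most $K$ consists of the vertices and edges of such a clique.

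Give each element a variable over $\mathbf F$, charged by $c$. For each set, with variables $z_1,\dots,z_n$, add crisp constraints $S(u_{l-1},u_l,z_l)$ for $l\in[n]$. Here $u_0=u$, $u_n=v$, and the other $u_l$ are fresh variables. The budget is $K\cdot c(z)$.

Given a clique, assign $z$ to its elements and $\mathsf x$ to the rest. Each chain switches from $u$ to $v$ at its unique selected element. Conversely, in any solution each chain has a step $(u_{l-1},u_l)\notin E$. The element at that step costs at least $c(z)$. So within the budget, these elements form a hitting set of size at most $K$. ∎

A binary CSP is *$r$-list satisfiable* if each variable can be given a list of at most $r$ values so that every constraint is satisfied by some pair from the two lists.

**Theorem 17** (Guruswami, Ren and Sandeep [13]). *For every fixed $r$, it is W[1]-hard, parameterized by the number of variables, to distinguish satisfiable binary CSP instances from those that are not $r$-list satisfiable.*

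**Lemma 18.** *If Γ has an NU polymorphism and a crossing, then MinCSP(Γ) is W[1]-hard.*

*Proof.* Let the crossing have width $k$. Take a binary CSP with domain $[n]$ and $m$ constraints. We may assume that the constraints are nonempty and that there is at most one on each pair of variables. For each variable $u$, each $0\le t\le n$ and all $a,a'\in D$, create a variable $(u,t,a,a')$. Its intended value is $a$ if $u\le t$, and $a'$ otherwise.

Consider a constraint $X\subseteq[n]^2$ on $(u,v)$. Make $X$ a frame by sorting it according to the value of $u$ and according to the value of $v$, breaking ties arbitrarily. Add the array of the crossing on $X$, with a deletable constraint for each of its variables. Extend each $b_y$ to the variables $(u,t,a,a')$ and $(v,t,a,a')$, using the values intended under the pair $y$. Require these variables and the array to lie together in $\mathrm{Sg}\{b_y:y\in X\}$. By (F3), this needs only polynomially many crisp constraints of bounded arity. The total budget is $km$.

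A solution of the CSP selects one $b_y$ in every gadget. These agree on shared variables and have total cost $km$.

Conversely, consider an assignment of cost at most $km$. On each gadget it has the form $f((b_y)_{y\in X})$. By rigidity, every gadget costs exactly $k$. So its polymorphism $f$ has a centre, and pivots there in both orders.

For a CSP variable $u$, let $s_u(t)$ be the binary operation that sends $(a,a')$ to the value of $(u,t,a,a')$. Put $i\in[n]$ in the list of $u$ if no operation occurs both among $s_u(0),\dots,s_u(i-1)$ and among $s_u(i),\dots,s_u(n)$. The listed positions divide this sequence into pieces with disjoint sets of operations. Hence the list has fewer than $|D|^{|D|^2}$ members.

In any gadget involving $u$, we have $s_u(t)=f_S$, where $S$ is the initial segment of pairs whose $u$-value is at most $t$. By pivoting, both coordinates of the centre belong to the corresponding lists. The centre is a pair in $X$, so the lists satisfy the constraint. The CSP is therefore $|D|^{|D|^2}$-list satisfiable, and Theorem 17 applies. ∎

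## 5 Concluding remarks

An exact algorithm gives an approximation by self-reduction. So, unless W[1] has randomized FPT algorithms, MinCSP(Γ) is randomized FPT exactly when it is FPT-approximable and the core of Γ has an NU polymorphism and no crossing. To classify all finite languages, it remains to show that the two algebraic conditions imply approximability within some computable ratio.

The dependence of our running time on $k$ is computable, but it comes from Ramsey and compactness arguments and we give no explicit bound. For particular languages, the algorithms of [9, 14, 16] have explicit running times. We also leave open whether the choice of containers can be derandomized, and whether the existence of a crossing is decidable from Γ.
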